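# Random rotations in representations of almost exponential dimension

Claude

*Autonomous unpublished manuscript*

Let $G=G_N$ be one of the groups $SO(N)$, $SU(N)$, and let $\omega_1,\dots,\omega_n$ be in $G$. Our subject is the norm
$$\Big\|\sum_{i=1}^n\pi(\omega_i)\Big\|,\tag1$$
where $\pi$ is a non-trivial irreducible unitary representation of $G$. We want a single $n$-tuple for which (1) is close to its value in the free group for as many $\pi$ as possible.

Let $F_n$ be the free group on $g_1,\dots,g_n$ and $\lambda$ its left regular representation. The elements $g_i^{\pm1}$ will be called letters. For $w\in F_n$ we write $w(\omega)\in G$ for the result of substituting $\omega_i$ for $g_i$. For $f\in\mathbf C[F_n]$ we put $\pi(f(\omega))=\sum f(w)\pi(w(\omega))$, and $|f|$ is the element with coefficients $|f(w)|$. Let $V=\mathbf C^N$. The *degree* $k(\pi)$ is the least $k$ such that $\pi$ occurs in $(V\oplus\overline V)^{\otimes k}$. For instance, the spherical harmonics of degree $k$ form a representation of $SO(N)$ of degree $k$.

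Recall that $\|\sum\lambda(g_i)\|=2\sqrt{n-1}$. Pisier [P] showed that $\|\sum u_i\otimes\bar u_i\|\ge2\sqrt{n-1}$ for all unitaries $u_i$. He deduced the lower bound in the theorem of Lubotzky, Phillips and Sarnak [LPS], by which $2\sqrt{n-1}$ is the least possible norm of a sum of $n$ rotations on $L_2^0(S^2)$ when $n-1$ is an odd prime. He pointed out that both bounds were open for $SO(N)$ with $N>3$. The lower bound is now known in general (see [PP]).

For the upper bound, the natural candidates are independent Haar distributed elements $U=(U_1,\dots,U_n)$, with $N$ large. After Haagerup and Thorbjørnsen [HT], one asks for *strong convergence*, meaning $\|\pi(f(U))\|\to\|\lambda(f)\|$ for all $f$. This was proved for $\pi=V$ by Collins and Male [CM], and for degrees up to $c\log N/\log\log N$ by Bordenave and Collins [BC]. For $SU(N)$, Magee and de la Salle [MS] reached $\dim\pi\le\exp(N^a)$ with $a<1/42$, and Chen, Garza-Vargas and van Handel [CGH] reached $a<1/3$. These two proofs integrate polynomials of degree at least $k(\pi)\log\dim\pi$, by formulas that need this degree to be below $N$. Thus $a=1/2$ is a barrier for them. Our main result covers every $a<1$.

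**Theorem 1.** *Let $n\ge2$ and $a<1$. For every $f\in\mathbf C[F_n]$,*
$$\max_{\pi\ne1,\ k(\pi)\le N^a}\Big|\,\|\pi(f(U))\|-\|\lambda(f)\|\,\Big|\longrightarrow0\tag2$$
*in probability as $N\to\infty$. The same holds for the maximum over all non-trivial irreducible $\pi$ with $\dim\pi\le\exp(N^a)$.*

We use no integration formula. If $\pi(f(U))$ has an eigenvalue that is too large, we choose the eigenvectors smoothly in $U$, and use their derivatives to orient the edges of the Cayley tree. This gives a contradiction at once in low degree. In higher degree, the orientation can fail only if the eigenvectors are concentrated on a small set, which can be detected on a small fraction of the tensor factors. The theorem in a lower degree excludes this, and so we can argue by induction.

We begin with two general lemmas. The first is a form of the classical proof of Kesten's bound [K] by orienting the tree.

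**Lemma 2.** *Let $\sigma$ be a unitary representation of $F_n$. Suppose there are operators $z_s\ge0$, indexed by the letters, such that $\sum_sz_s\le1$ and $\sigma(s)^*z_s\sigma(s)+z_{s^{-1}}=1$. Then $\|\sigma(f)\|\le\|\lambda(f)\|$ for all $f$.*

**Proof.** Consider the tree with edges $\{w,sw\}$ and its compactification $F_n\cup\partial F_n$. Give the mass $\sigma(w)^*z_s\sigma(w)$ to the closed half-tree entered by going from $w$ to $s^{-1}w$. Give the mass $\sigma(w)^*(1-\sum z_s)\sigma(w)$ to the vertex $w$. By hypothesis this is a positive, additive and equivariant measure of total mass $1$ on the clopen sets. By Stinespring's theorem, $\sigma$ is contained in a covariant representation of $C(F_n\cup\partial F_n)$. The action of $F_n$ on this space is amenable, so $\sigma$ is weakly contained in $\lambda$ (see [BO, Ch. 4, 5]). ∎

The next lemma bounds a coefficient of a tensor product by the quadratic forms $\mathrm{Tr}(tutu^*)$ of [P]. The point is that the left side is not squared. Conditioning on the first few factors is a device familiar from de Finetti theorems, cf. [BH].

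**Lemma 3.** *Let $\zeta\in H_1\otimes\dots\otimes H_m\otimes H_0$, let $\sigma_j$ be the partial trace of $\zeta\zeta^*$ onto $H_j$, and let $u=u_1\otimes\dots\otimes u_m\otimes1$ with $u_j$ unitary. Then*
$$|\langle u\zeta,\zeta\rangle|\le\frac1m\sum_{j=1}^m\mathrm{Tr}(\sigma_j^{1/2}u_j\sigma_j^{1/2}u_j^*)+\frac{\|\zeta\|^2}m .$$

**Proof.** We may assume that $\|\zeta\|=1$ and, by approximation, that the spaces are finite dimensional. For states $\sigma,\sigma'$ let $F=\|\sigma^{1/2}\sigma'^{1/2}\|_1$ and $A=\mathrm{Tr}(\sigma^{1/2}\sigma'^{1/2})$. Hölder's inequality gives $A\ge F^2\ge2F-1$. We use three standard facts (see [W]): $F$ increases under channels; some measurement has outcome laws $p,p'$ with $\sum\sqrt{p_xp'_x}=F$; and $A$ is jointly concave (Lieb).

Let $F_j$ be the value of $F$ for the restrictions of $\zeta$ and $u\zeta$ to the first $j$ factors. Then $1=F_0\ge\dots\ge F_m\ge|\langle u\zeta,\zeta\rangle|$. Measure the first $j-1$ factors optimally, and let $\sigma_x,\sigma'_x$ be the conditional states on $H_j$. Then $F_j\le\sum\sqrt{p_xp_x'}\,F(\sigma_x,\sigma'_x)$, and hence
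$$A(\sigma_j,u_j\sigma_ju_j^*)\ge\sum\sqrt{p_xp'_x}\,A(\sigma_x,\sigma'_x)\ge2F_j-F_{j-1}.$$
It remains to average over $j$. ∎

We equip the Lie algebra $\mathfrak g$ with the scalar product $\mathrm{Tr}(X^*Y)$ and an orthonormal basis $(E_\nu)$. The symbol $\|X\|$ always means the operator norm. Put $S(X)=-i\,d\pi(X)$ and $S_\nu=S(E_\nu)$. If $\mu_\pi$ is the highest weight and $\varrho$ the half-sum of the positive roots, then $\sum S_\nu^2$ is the scalar $c_\pi=|\mu_\pi|^2+\langle\mu_\pi,2\varrho\rangle$. For $1\le k=k(\pi)\le N/4$ this gives
$$|\mu_\pi|\le k,\qquad kN/4\le c_\pi\le2kN.\tag3$$
On a component $\pi'$ of $\pi\otimes\sigma$, the operator $\sum S^\pi_\nu\otimes S^\sigma_\nu$ equals $(c_{\pi'}-c_\pi-c_\sigma)/2$, and $\mu_{\pi'}-\mu_\sigma$ is a weight of $\pi$. Hence
$$\sum S_\nu^\pi\otimes S_\nu^\sigma\le|\mu_\pi||\mu_\sigma|,\qquad\Big\|\sum S^V_\nu\otimes S_\nu^\sigma\Big\|\le\sqrt{c_\sigma}+2N,\tag4$$
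and likewise for $\overline V$. Also $\sqrt{c_{\pi'}}\le\sqrt{c_\pi}+\sqrt{c_\sigma}$.

Given a finite family $\mathcal R$ of non-trivial irreducible representations, let
$$\mathcal H=\bigoplus_{\pi\in\mathcal R}L_2(G^n;\mathrm{End}\,V_\pi),$$
with the Hilbert-Schmidt norm on $\mathrm{End}\,V_\pi$. Operators on $V_\pi$ act by left multiplication. All our operators preserve the summands and all estimates are uniform in $\pi$, so we write $k,c$ for $k(\pi),c_\pi$. We denote by $\pi(w)$ the multiplication by $\pi(w(U))$.

For a letter $s$, let $P_{s,\nu}$ be $-i$ times the derivative along $s(U)\mapsto e^{tE_\nu}s(U)$. Let $\Delta=\sum_{i,\nu}P_{g_i,\nu}^2$, and let $\mathcal H_r$ be the spectral subspace $\{\Delta\le r^2\}$. Then $\pi(w)$ maps $\mathcal H_r$ into $\mathcal H_{r+|w|\sqrt c}$. Multiplication by a polynomial of degree $l$ in the entries of $U,\overline U$ maps it into $\mathcal H_{r+l\sqrt N}$.

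The self-adjoint operators
$$x_s=c^{-1}\sum_\nu S_\nu P_{s,\nu}$$
commute with $\Delta$, and by Leibniz's rule
$$\pi(s)^*x_s\pi(s)+x_{s^{-1}}=1.\tag5$$
One may think of $x_s$ as recording whether $s$ was the last letter applied, much as in Zhandry's compressed oracles [Z].

**Lemma 4.** *Let $f=f_1^*f_1$, $0<b<1$ and $0<\theta<\theta'$. Assume that the members of $\mathcal R$ have degree at most $N^b$, and put $T=\bigoplus\pi(f(U))$. Assume that $\mathbf P(\|T\|\ge\theta')$ is bounded below along a sequence of $N$'s. Then along this sequence there are unit vectors $\psi\in\mathcal H_r$, with $r=N^{b+1/2}\log N$, such that:*

*(i) $\|1_{T<\theta}\psi\|\to0$;*

*(ii) $\psi$ is at distance $o(1)$ from a function of $U$ with pointwise norm $O(1)$;*

*(iii) $\psi(uUu^{-1})=\pi(u)\psi(U)\pi(u)^{-1}$ for $u\in G$.*

**Proof.** Let $D_N=\sum\dim\pi$ and $\beta=2\log(ND_N)/(\theta'-\theta)=O(N^b\log N)$. Add to $T$ a one-dimensional block equal to $\theta'$. Call the result $T'$, and put $\mathcal Z=\mathrm{Tr}\,e^{\beta T'}$ and $\rho=e^{\beta T'}/\mathcal Z$. Let $\partial$ be a derivative along a one-parameter subgroup, and let $A=\partial T'-\mathrm{Tr}(\rho\,\partial T')$. Then
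$$\partial\rho^{1/2}=\frac\beta2\int_0^1\rho^{t/2}A\rho^{(1-t)/2}dt,$$
$$\partial^2\log\mathcal Z=\beta\,\mathrm{Tr}(\rho\,\partial^2T')+\beta^2\int_0^1\|\rho^{t/2}A\rho^{(1-t)/2}\|_2^2\,dt.$$
Sum over the directions and integrate over $G^n$. Since $\Delta\log\mathcal Z$ has mean zero and $\|\Delta T\|=O(N^{1+b})$, we get
$$\langle\Delta\rho^{1/2},\rho^{1/2}\rangle=O(\beta N^{1+b})=o(r^2).$$
Now remove the extra block from $\rho^{1/2}$. What remains has pointwise norm at most $1$, and at least $1/\sqrt2$ where $\|T\|\ge\theta'$. Its part in $\{T<\theta\}$ has squared norm at most $D_Ne^{-\beta(\theta'-\theta)}=o(1)$. Project it onto $\mathcal H_r$ and normalize. ∎

Along an ultrafilter, the functions $\langle\pi(w)\psi,\psi\rangle$ converge to a positive definite function. Its cyclic representation $\sigma$ will be called the *limit representation*. By (i), $\|\sigma(f)\|\ge\theta$.

Let $B_b(f)$ be the infimum of the numbers $\theta$ such that, with probability tending to $1$, we have $\|\pi(f(U))\|\le\theta$ for all $\pi\ne1$ of degree at most $N^b$.

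**Lemma 5.** *$B_{1/3}(f)\le\|\lambda(f)\|$ for all $f$.*

**Proof.** We may assume $f=f_1^*f_1$. If the claim fails, apply Lemma 4 with $b=1/3$ and $\theta>\|\lambda(f)\|$. The operators $-P_{s,\nu}$ generate a regular representation of $G$. So by (3) and (4), $x_s\ge-12r/N=-o(1)$ on $\mathcal H_{3r}$. By (5), $x_s\le1+o(1)$ on $\mathcal H_{2r}$.

If $\eta$ satisfies (iii), then $\sum_sP_{s,\nu}\eta=S_\nu\eta-\eta S_\nu$. By (4) for $\pi\otimes\bar\pi$, we get $\sum x_s\le1+4k/N$ on such vectors. This applies to the span of the $\pi(w)\psi$. The forms $x_s$ thus converge to operators to which Lemma 2 applies in the limit representation, a contradiction. ∎

Here is the inductive step.

**Lemma 6.** *Let $1/3<a<1$. Let $f=f_1^*f_1\neq0$ with $\sum|f(w)|\le1$, and let $\|\lambda(f)\|<\theta_0\le1$. There is $\delta>0$ such that, for all $b\in(1/3,a]$,*
$$B_b(f)\le\max\Big\{\theta_0,\ B_{b-\delta}(f),\ \liminf_{\ell\to\infty}B_{b-\delta}(|f^\ell|)^{1/\ell}\Big\}.\tag6$$

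The proof uses three more lemmas, for which we now fix the notation. Let $q=\|\lambda(f)\|$, and let $d$ be the maximal length of a word in the support of $f$. For a small $\kappa>0$, put
$$\alpha=\tfrac12\min(1-a,\tfrac13),\qquad L=[\kappa\log N],\qquad\delta=\tfrac\kappa{10}\min\big(1,\log(\theta_0/q)\big),$$
$$m=[5N^\delta],\qquad\tau=m^7q^L=o(\theta_0^L),\qquad t=N^{\alpha-1-b}.$$
We write $\varepsilon$ for any quantity bounded by $e^{O(L)}N^{-\alpha/2}$, where the constant in the exponent depends only on $n$ and $f$. We take $\kappa$ so small that each of the finitely many such quantities below is $o(q^L)$, and that $e^{O(L)}\le N^{1/20}$ wherever it occurs.

Suppose that (6) fails, and choose $\theta$ strictly between its two sides. Then Lemma 4 applies to the family of representations with $N^{b-\delta}<k\le N^b$, and provides $r$ and $\psi$. Note that $N^{1+b}/m\le c\le2N^{1+b}$. We view $V_\pi$ as a subspace of $(V\oplus\overline V)^{\otimes k}$, so that $S(X)$ is a sum of $k$ commuting terms, each of norm at most $\|X\|$.

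We first replace the $P_{s,\nu}$ by commuting operators, as in von Neumann's model of measurement. Let $\varphi_t$ be the centered Gaussian density on $\mathfrak g^n$ with variance $t$ in each coordinate. Define an isometry $\mathcal L$ from $\mathcal H$ into the square integrable functions on $G^n\times\mathfrak g^n$ by
$$\mathcal L\eta(\omega,Z)=\varphi_t(Z)^{1/2}\eta(U),\qquad U_i=e^{Z_i}\omega_i.$$
Let $J=(J_1,\dots,J_n)\in\mathfrak g^n$ be the Fourier variable dual to $Z$. Put $J_{g_i}=J_i$ and $J_{g_i^{-1}}=-\omega_i^{-1}J_i\omega_i$. With the words evaluated at $\omega$, let
$$y_s(w)=c^{-1}S(w^{-1}J_sw),\qquad K(v,w)=c^{-1}\sum_\nu S(v^{-1}E_\nu v)S(w^{-1}E_\nu w).$$
Let $W$ be the ball of radius $(2d+4)L$ in $F_n$, and let $\mathrm{tr}=N^{-1}\mathrm{Tr}$. Let $\Omega_0$ be the set where $\max\|J_i\|\le5\sqrt{N/t}$. Let $\Omega\subset\Omega_0$ be the subset where moreover $|\mathrm{tr}\,v(\omega)|\le N^{-1/2}$ for all $v\ne1$ in $W^2$. By (3),
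$$\sqrt k\,\|J_s\|/c\le\varepsilon\quad\text{on }\Omega_0.\tag7$$

**Lemma 7.** *(i) $\|1_{\Omega_0^c}\mathcal L\eta\|\le\varepsilon\|\eta\|$ for $\eta\in\mathcal H_{4r}$, and $\|1_{\Omega^c}\mathcal L\psi\|\to0$.*

*(ii) On $\Omega$, the operator matrix $(K(v,w))_{v,w\in W}$ has norm $O(1)$. This remains true if $S$ is replaced by its part acting on any subset of the $k$ tensor factors.*

**Proof.** (i) Let $\|\eta\|=1$ and $F(\omega,Z)=\eta(e^Z\omega)$. The differential of $\exp$ is a contraction, so $t\int|\nabla_ZF|^2\varphi_t\le16tr^2$. This integral is the mean of the number operator in the Hermite expansion of $\mathcal L\eta$, and the Fourier transform preserves it. By the Gaussian logarithmic Sobolev inequality (see [Le]), the law of $J$ in the state $\mathcal L\eta$ has entropy at most $32tr^2$ relative to $\varphi_{1/4t}$. The latter gives $\Omega_0^c$ a mass at most $ne^{-N}$. Hence $\|1_{\Omega_0^c}\mathcal L\eta\|^2=O((tr^2+1)/N)$, which is the first claim.

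For the second, by Lemma 4 (ii), it suffices to show that $\mathbf E|\mathrm{tr}\,v(U)|^2=O(|v|^2/N^2)$ for $1\le|v|=O(L)$. The variance has this size by the Poincaré inequality on $G^n$, whose spectral gap is of order $N$. For $A,B\in G$ we have
$$\sum\mathrm{Tr}(E_\nu AE_\nu B)=-\gamma\,\mathrm{Tr}A\,\mathrm{Tr}B+O(N),$$
with $\gamma=1$ or $1/2$. Let $v$ be cyclically reduced, with first letter $s$. Since $\sum P_{s,\nu}\mathrm{Tr}(E_\nu v(U))$ has mean zero,
$$\mathbf E\,\mathrm{tr}\,v=\sum\pm\,\mathbf E(\mathrm{tr}\,v'\,\mathrm{tr}\,v'')+O(|v|/N).$$
The sum runs over at most $|v|$ splittings $v=v'v''$ into non-empty words. Induction on the length gives $\mathbf E\,\mathrm{tr}\,v=O(|v|/N)$.

(ii) The matrix is $c^{-1}\Phi^*\Phi$, where $\Phi(\eta_v)=\sum_{v,\nu}E_\nu\otimes S(v^{-1}E_\nu v)\eta_v$. By the triangle inequality we may treat the factors $V$ and $\overline V$ separately. Completing $(E_\nu)$ to a basis of $\mathfrak u(N)$ can only increase the norm, and then $-\sum E_\nu\otimes E_\nu$ is the flip. The $(v,w)$ entry of $\Phi^*\Phi$ becomes a sum of at most $k$ terms of norm $|\mathrm{Tr}(vw^{-1})|$ and at most $k^2$ unitaries. Hence
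$$\|\Phi\|^2=O\big(kN(1+|W|N^{-1/2})+|W|k^2\big)=O(c).\qquad∎$$

Put $x_s(w)=\pi(w)^*x_s\pi(w)$. Let $e_s(w)=1$ if the reduced word $w$ begins with $s$, and $e_s(w)=0$ otherwise.

**Lemma 8.** *For $|w|\le(d+1)L$ there are self-adjoint matrix functions $R_s(w)$ of $\omega$ such that the operators $\tilde x_s(w)=e_s(w)+y_s(w)+R_s(w)$ have the following properties.*

*(i) $\|\tilde x_s(w)\mathcal L\eta-\mathcal Lx_s(w)\eta\|\le\varepsilon\|\eta\|$ for $\eta\in\mathcal H_{3r}$.*

*(ii) On $\Omega_0$, the commutator of any two of them has norm at most $\varepsilon$.*

*(iii) On $\Omega$, $\sum_wR_s(w)^2=O(L^2)$.*

**Proof.** By (5), $x_{s^{-1}}(w)=1-x_s(sw)$, and we define $\tilde x_{s^{-1}}(w)$ by the same rule. So it suffices to treat $s=g_i$, for words one letter longer. Leibniz's rule gives
$$x_s(w)=e_s(w)+x^0+\sum\pm K(w,w'),\qquad x^0=c^{-1}\sum S(w^{-1}E_\nu w)P_{s,\nu}.$$
Here the words are evaluated at $U$, and $w'$ runs over some of the proper right factors of $w$. We put $R_s(w)=\sum\pm\mathrm{Re}\,K(w,w')$, evaluated at $\omega$.

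Each $K$ has the form $c^{-1}\sum O_{\nu\nu'}S_\nu S_{\nu'}$ with $O$ orthogonal. For any matrix $O$, such an expression has norm at most $\|O\|$.

(i) Let $\eta\in\mathcal H_{4r}$ be a unit vector. We use $U$ and $Z$ as variables, and note that they are independent. Put $z=\max\|Z_j\|$, so that $\mathbf Ez^2=O(tN)$. By differentiation, $\varphi_t^{-1/2}y_s(w)\mathcal L\eta=A_1+A_2$, where
$$A_1=\frac i{2tc}S(Z')\eta(U),\qquad Z'=w(\omega)^{-1}Z_iw(\omega),$$
$$A_2=\int_0^1c^{-1}\sum S(b_\vartheta^{-1}E_\nu b_\vartheta)(P_{s,\nu}\eta)(U)\,d\vartheta,\qquad b_\vartheta=e^{\vartheta Z_i}w(\omega).$$

For fixed $U$, the differential of $Z\mapsto Z'$ has norm at most $1+O(Lz)$. By the Gaussian Poincaré inequality, $A_1$ differs from its mean over $Z$ by $O((tc)^{-1/2})=\varepsilon$ in $L_2$. That mean is $iM_1(U)\eta(U)$, where $M_1$ is a self-adjoint matrix polynomial of degree $O(L)$.

For $A_2$, fix $Z$ and consider one tensor factor. For a matrix polynomial $b(U)$ we have
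$$\sum E_\nu\,b\,P_{s,\nu}\eta=\sum E_\nu P_{s,\nu}(b\eta)-\sum E_\nu(P_{s,\nu}b)\eta.$$
We apply this to $b_\vartheta$, and to $b_\vartheta-w(U)$, which has norm $O(Lz)$. By (4), the first sum on the right is $O((r+N)\sup\|b\|)$. Since $\|\sum E_\nu AE_\nu\|\le N\|A\|$, the second is $O(LN)$ in the first case and $O(L^2Nz)$ in the other. Summing over the $k$ factors,
$$\|A_2-x^0\eta\|=O\big(L^2k(r+N)\sqrt{tN}/c\big)=\varepsilon.$$
Here we used $2\alpha\le\min(b,1-b)$. Replacing $\omega$ by $U$ in $R_s(w)$ costs $O(L^2z)$, which is $\varepsilon$ in $L_2$.

Altogether, on $\mathcal H_{4r}$,
$$\|\tilde x_s(w)\mathcal L\eta-\mathcal L(x_s(w)+iM)\eta\|\le\varepsilon\|\eta\|,$$
where $M=M_1-\sum\pm\mathrm{Im}\,K(w,w')$ is a self-adjoint polynomial in $U,\overline U$ of degree $O(L)$. Since $\tilde x_s(w)$ and $x_s(w)$ are self-adjoint, the compression of $M$ to $\mathcal H_{4r}$ has norm at most $\varepsilon$. But $M$ maps $\mathcal H_{3r}$ into $\mathcal H_{4r}$, and (i) follows.

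(ii) We have $\|[S(X),S(X')]\|\le2k\|X\|\|X'\|$. The commutator $[S(X),K]$ is obtained, up to a scalar of modulus $1$, by replacing $O$ with $[\mathrm{ad}X,O]$. So it has norm at most $4\|X\|$. By (7), this takes care of the commutators involving a $y$.

The map $X\mapsto[\mathrm{ad}X,O]$ has norm $O(\sqrt N)$ from $\mathfrak g$ to the Hilbert-Schmidt operators, and the column $(S_\nu S_{\nu'})$ has norm $c$. Hence the column and the row $([S_\nu,K])_\nu$ have norm $O(\sqrt N)$. By Cauchy-Schwarz, two operators $K$ commute up to $O(\sqrt{N/c})=\varepsilon$.

(iii) We have $K(w,w')=K(1,v)$, where $v=w^{-1}w'\ne1$. Each $v$ arises from $O(L)$ pairs. Indeed, let $F_n$ act on the left on its Cayley tree. As $w'$ is a right factor of $w$, the vertex $x=w'^{-1}$ lies on the geodesic from $vx$ to $1$. So $x$ lies on the axis of $v$, or on the geodesic from $1$ to this axis. Finally, by Lemma 7 (ii),
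$$\sum_{v\in W}(\mathrm{Re}\,K(1,v))^2\le\sum_{v\in W}K(1,v)K(v,1)=O(1).$$
Since $R_s(w)$ has $O(L)$ terms, (iii) follows. ∎

Let $p=|f^L|$. Then
$$p(w^{-1})=p(w),\qquad\sum p(w)\le1,\qquad\sum p(w)^2\le q^{2L}.$$
Fix $w_0\in F_n$, and put
$$\Lambda=\sum_wp(w)\sum_sy_s(w_0w)^2.$$
The induction hypothesis enters in the next lemma.

**Lemma 9.** *If $\Psi=\mathcal L\psi$, then $\langle\Lambda(\Lambda+\tau)^{-1}\Psi,\Psi\rangle\to0$.*

**Proof.** Let $\xi=1_\Omega\Lambda(\Lambda+\tau)^{-1}\Psi$. By Lemma 7 (i), it suffices to show that $\langle\xi,\Psi\rangle\to0$. We will split the system into $m$ parts, each of which can detect that $\Lambda$ is large.

Colour the $k$ tensor factors independently and uniformly with $2m$ colours, and regard the colouring as a new variable. Let $S^l$ be the part of $S$ acting on the colour $l$. Let $t'=m^{-2}N^{-1-b}$, and define an isometry by
$$\mathcal M\eta(\omega,Y,X^1,\dots,X^{2m})=\eta\Big(\omega,Y+\sum X^l\Big)\prod\varphi_{t'}(X^l)^{1/2},$$
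where $Y,X^l\in\mathfrak g^n$. Let $J,J^l$ be the variables dual to $Y,X^l$. The Fourier transform of $\mathcal M\eta$ is $\hat\eta(\omega,J)\prod\varphi_{1/4t'}(J^l-J)^{1/2}$. Thus the $J^l-J$ are Gaussian, and independent of each other and of everything else. For $j\le m$ put
$$y_s^l(w)=2mc^{-1}S^l(w^{-1}J^l_sw),\qquad\Sigma_j=\sum_{w,s}p(w)\,y_s^{2j-1}(w_0w)\,y_s^{2j}(w_0w).$$
We claim that, for $\eta$ supported in $\Omega$,
$$\|\Sigma_j\mathcal M\eta-\mathcal M\Lambda\eta\|=O\big(m^{5/2}q^{L/2}\|\Lambda^{1/2}\eta\|+m^5q^L\|\eta\|\big).\tag8$$

To see this, fix $s$ and write $y^l=u^l+n^l$, according to $J^l=J+(J^l-J)$. For a fixed word, consider a common eigenbasis of the $k$ summands of $y$. In it, $u^l-y$ is a sum of $k$ independent centered variables bounded by $2m\|J_s\|/c$. By (7), its $L_4$ norm is at most $\varepsilon$. So replacing $u^{2j-1}u^{2j}$ by $y^2$ costs $\varepsilon(\|\Lambda^{1/2}\eta\|+\|\eta\|)$ in total.

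Next, by Lemma 7 (ii), if the vectors $\zeta_v$ do not depend on $J^l-J$, then
$$\Big\|\sum_vn^l(v)\zeta_v\Big\|^2=O\Big(\frac{m^2}{t'c}\Big)\sum\|\zeta_v\|^2=O(m^5)\sum\|\zeta_v\|^2.$$
We have $y^{2j-1}y^{2j}-u^{2j-1}u^{2j}=n^{2j-1}y^{2j}+n^{2j}u^{2j-1}$. Applying the last estimate to both terms, with $\max p\le q^L$ and $\sum p^2\le q^{2L}$, gives (8).

Let $Q_j$ be the spectral projection $\{|\Sigma_j|>m^6q^L\}$. Apply (8) to $\eta=1_\Omega(\Lambda+\tau)^{-1}\Psi$. Here $\Lambda\eta=\xi$, $\|\eta\|\le1/\tau$ and $\|\Lambda^{1/2}\eta\|\le\tau^{-1/2}$. We obtain
$$\|(1-Q_j)\mathcal M\xi\|=O(1/m).\tag9$$
Now let $u$ be Haar distributed in $G$. By Schur's lemma, on $\Omega$ we have
$$\mathbf E_u\,\pi(u)^*y_s(w)^2\pi(u)=\frac{\mathrm{Tr}(J_s^*J_s)}{c\dim\mathfrak g}\le\varepsilon.$$
So the part of $\pi(u)\xi$ in $\{\Lambda>q^L\}$ has mean square norm $o(1)$. Applying (8) to the remaining part, we find
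$$\mathbf E_u\|Q_j\pi(u)\mathcal M\xi\|^2=o(1).\tag{10}$$

Fix $\ell$, and put $B=B_{b-\delta}(|f^\ell|)+\theta^\ell/\ell$ and $\omega'=e^Y\omega$. Let $\mathcal G$ be the following event, which depends only on $\omega$, $Y$ and the colouring:

- each pair of colours $\{2j-1,2j\}$ is used at most $2k/m$ times;
- the element $|f^\ell|(\omega')$ has norm at most $B$ in every non-trivial irreducible representation of degree at most $N^{b-\delta}$.

By Lemma 4 (ii), $\|1_{\mathcal G^c}\mathcal M\Psi\|\to0$. Put $\zeta=1_{\mathcal G}\mathcal M\xi$.

Fix $\pi$, $\omega$, $Y$ and the colouring, in $\mathcal G$. Let $H_j$ be the tensor product of the factors of colours $2j-1,2j$ with the $L_2$ space of the variables $X^{2j-1},X^{2j}$. The projection $Q_j$ acts on $H_j$. The group $G$ acts there by a representation $\pi_j$, and the components of $\pi_j\otimes\bar\pi_j$ have degree at most $4k/m\le N^{b-\delta}$. Let $\sigma_j$ be as in Lemma 3. Then
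$$\sum_w|f^\ell(w)|\,\mathrm{Tr}\big(\sigma_j^{1/2}\pi_j(w(\omega'))\sigma_j^{1/2}\pi_j(w(\omega'))^*\big)\le B\,\mathrm{Tr}\,\sigma_j+I_j,$$
where $I_j$ is the squared norm of the $G$-invariant component of $\sigma_j^{1/2}$. That is, $I_j=\mathbf E_u\mathrm{Tr}(\sigma_j^{1/2}\pi_j(u)\sigma_j^{1/2}\pi_j(u)^*)$. Inserting $1=(1-Q_j)+Q_j$ and using Cauchy-Schwarz, we get
$$I_j\le\|\zeta\|\,\big(\|(1-Q_j)\zeta\|+\mathbf E_u\|Q_j\pi(u)\zeta\|\big).$$
We now integrate over the variables that were fixed. By (9), (10) and Lemma 3,
$$\langle T(\omega')^\ell\zeta,\zeta\rangle\le B+o(1).\tag{11}$$

In (11) we may replace $\omega'$ by $U=e^Z\omega$, where $Z=Y+X$ and $X=\sum X^l$. Indeed, in the state $\mathcal M\xi$, the variable $X$ is Gaussian of variance $2mt'$ and independent of $(\omega,Z)$. By Duhamel's formula,
$$\mathbf E_X\|(\pi(e^{Z_i-X_i})-\pi(e^{Z_i}))v\|^2\le2mt'c\|v\|^2\le4\|v\|^2/m$$
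for any fixed vector $v$. The same holds for the inverses, and for words one telescopes.

By Lemma 4 (i), $\langle T(U)^\ell\zeta,\zeta\rangle\ge\theta^\ell|\langle\zeta,\mathcal M\Psi\rangle|^2-o(1)$. Hence $\limsup\langle\xi,\Psi\rangle^2\le B/\theta^\ell$. By the choice of $\theta$, the right side is arbitrarily small for suitable $\ell$. ∎

**Proof of Lemma 6.** Let $\chi:\mathbf R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1/3]$ and $\chi(1-x)=1-\chi(x)$. Put
$$z_s=\chi(x_s),\qquad z_s(w)=\chi(x_s(w)),\qquad\tilde z_s(w)=\chi(\tilde x_s(w)).$$
Then (5) holds with $z$ in place of $x$. We will show that, for $s\ne s'$ and every $w_0$,
$$\|z_sz_{s'}\pi(w_0)\psi\|\to0.\tag{12}$$

A product of $e^{O(L)}$ operators $z_s(w)$, with $|w|\le(d+1)L$, maps $\psi$ into $\mathcal H_{2r}$. Write $\chi'$ as a Fourier integral and use Duhamel's formula. Lemma 8 (i) and (ii) then hold with $z,\tilde z$ in place of $x,\tilde x$, for vectors in $\mathcal H_{2r}$. By Lemma 7 (i), the $z_s(w)$ therefore commute up to $\varepsilon$ on the vectors occurring below.

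Let
$$A(w)=z_{s'}(w_0w)z_s(w_0w)^2z_{s'}(w_0w),\qquad A=A(1),$$
$$\Theta=\sum p(w)A(w)^2,\qquad D=[1/\tau],\qquad h=(1-\Theta)^D\psi.$$
Note that $A(w)=\pi(w)^*A\pi(w)$ and $0\le\Theta\le1$. Define $\tilde A(w)$ and $\tilde\Theta$ in the same way from $\tilde z$.

We first check that $h$ is close to $\psi$. The word $w_0w$ does not begin with both $s$ and $s'$. For a letter with which it does not begin, we have $\tilde z^2\le9\tilde x^2\le18(y^2+R^2)$. By Lemma 8 (ii) and (iii), on $\Omega$,
$$\tilde\Theta\le18\Lambda+O(L^2q^L)+\varepsilon=18\Lambda+o(\tau).$$
For $0\le x\le1$ we have $1-(1-x)^D\le2x/(x+\tau)$, and the last function is operator monotone. Hence, by Lemmas 7 and 9,
$$\|\psi-h\|^2\le\|(1-(1-\tilde\Theta)^D)\Psi\|^2+o(1)\le36\langle\Lambda(\Lambda+\tau)^{-1}\Psi,\Psi\rangle+o(1)\to0.$$

Next, commuting $A$ with $A(w)$ gives
$$\langle\pi(w)Ah,Ah\rangle=\langle\pi(w)A(w)h,A(w^{-1})h\rangle+O(\varepsilon).$$
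Multiply by $f^L(w)$ and sum. Since $p$ is symmetric,
$$\langle T^LAh,Ah\rangle\le\langle\Theta h,h\rangle+\varepsilon\le\tau+\varepsilon=o(\theta^L).$$
As $T\ge0$, the part of $Ah$ in $\{T\ge\theta\}$ tends to $0$. By Lemma 4 (i), $\langle Ah,\psi\rangle\to0$. Hence $\langle A\psi,\psi\rangle\to0$, which is (12).

Let $\eta$ be a fixed linear combination of the vectors $\pi(w)\psi$. By (12),
$$\Big\|\sum z_s\eta\Big\|^2=\sum\|z_s\eta\|^2+o(1)\le\Big\langle\sum z_s\eta,\eta\Big\rangle+o(1).$$
So $\langle\sum z_s\eta,\eta\rangle\le\|\eta\|^2+o(1)$. Lemma 2 now applies to the limit representation and gives $\theta\le\|\lambda(f)\|$, a contradiction. ∎

**Proof of Theorem 1.** We may assume $a>1/3$. Let $f=f_1^*f_1$, normalized as in Lemma 6.

Suppose first that $f$ has non-negative coefficients. Then the last term in (6) equals $B_{b-\delta}(f)$. Starting from Lemma 5, finitely many applications of (6) give $B_a(f)\le\theta_0$, for any $\theta_0>\|\lambda(f)\|$. Hence $B_a(f_1)\le\|\lambda(f_1)\|$ whenever $f_1$ has non-negative coefficients.

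We pass to general $f$ by Haagerup's inequality [H], as is done in [MS]. It gives
$$B_a(|f^\ell|)\le\|\lambda(|f^\ell|)\|\le(d\ell+1)^2\|\lambda(f)\|^\ell.$$
So the last term in (6) is at most $\|\lambda(f)\|$, and the same induction gives $B_a(f)\le\|\lambda(f)\|$. This is the upper bound in (2).

By a diagonal argument, there are events of probability tending to $1$ on which all these upper bounds hold with errors tending to $0$. Choose any tuples in these events and any admissible $\pi_N$. They define a unital $*$-homomorphism from $C^*_\lambda(F_n)$ into an ultraproduct of matrix algebras. It is isometric, because $C^*_\lambda(F_n)$ is simple [Po]. This is the lower bound.

Finally, Weyl's formula gives $\log\dim\pi\ge c_0\min(k(\pi),N)$ for an absolute constant $c_0>0$. For $SU(N)$ this is in [MS, §2]. For $SO(N)$, with highest weight $(\mu_i)$, use
$$\dim\pi\ge\prod_{i<j}\big(1+(|\mu_i|+|\mu_j|)/N\big),\qquad k(\pi)\le\sum|\mu_i|.$$
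So the second statement follows from the first, with a slightly larger $a$. ∎

We now return to the question of [P]. Let $\rho_{N,k}$ be the representation of $SO(N)$ on the spherical harmonics of degrees $1,\dots,k$ on $S^{N-1}$. Taking $f=\sum g_i$ in Theorem 1, we obtain the following.

**Corollary 10.** *Let $n\ge2$, $a<1$, and let $k=k_N$ satisfy $1\le k\le N^a$.*

*(i) For independent Haar distributed $U_i\in SO(N)$,*
$$\Big\|\sum_1^n\rho_{N,k}(U_i)\Big\|\to2\sqrt{n-1}\quad\text{in probability.}$$

*(ii) For independent Haar distributed $U_i\in SU(N)$, the norm of $\sum_1^nU_i^{\otimes k}\otimes\overline{U_i}^{\otimes k}$ on the orthogonal complement of the invariant tensors tends to $2\sqrt{n-1}$ in probability.*

Part (i) is an asymptotic form of the bound of [LPS] on spheres of high dimension, with no arithmetic condition on $n$. Part (ii) says that random unitaries are asymptotically optimal tensor product expanders, in the sense of [HH], up to order $N^a$.

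**Remark.** We have not settled the upper bound asked for in [P], which concerns all spherical harmonics at once for a fixed $N$. Moreover, we prove convergence only in probability, whereas [MS] gives almost sure convergence in its range. The condition $a<1$ is used in Lemma 7 and in the estimate of $A_2$ in Lemma 8. These are worst case estimates over all states. The average of $\Lambda$ that underlies (10) would remain small up to $\log\dim\pi$ close to $N^2$, which suggests the following.

**Conjecture.** *Theorem 1 holds for all non-trivial $\pi$ with $\dim\pi\le\exp(N^a)$, for every $a<2$.*
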